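\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main theorem (informal)}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Semidefinite Programming in Polynomial Time with Optimal Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that semidefinite programs (SDPs) can be solved to high accuracy in polynomial time and optimal storage at once. Suppose the SDP has an $n\times n$ variable, $m$ constraints, and a known bound on the trace of some solution. A deterministic interior-point method reaches accuracy $\eps$ while storing $O(m+n)$ numbers. In exact arithmetic it makes $O(n^{3/2}(m+\sqrt n)\log(mn/\eps))$ matrix--vector oracle calls. For sparse Max-Cut, this matches the flop count of the classical interior-point method, which needs quadratic storage. On a Turing machine, the storage is $O(m+n)$ words of logarithmic length and the time remains polynomial. Uniqueness, strict complementarity, and strict feasibility are not required. The solution is written out in factored form, with rank at most the numerical rank of the nearly optimal set. With $O(n+m\log m)$ words, we also obtain rank at most $\sqrt{2m}+1$ for every such SDP, although the factor itself may be far too large to hold in this much memory.
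\end{abstract}

\noindent\textbf{Key words.} Semidefinite programs, storage optimality, interior-point methods, low rank, space complexity.

\noindent\textbf{AMS subject classifications.} 90C22, 90C51, 90C06, 68Q25.

\section{Introduction}\label{sec:intro}

We study the standard-form semidefinite program (SDP)
\begin{equation}\label{P}\tag{P}
\text{minimize}\quad \ip CX\qquad\text{subject to}\quad \A X=b\quad\text{and}\quad X\succeq0 .
\end{equation}
Here $X,C,A_1,\dots,A_m$ are symmetric $n\times n$ matrices, $m\ge1$, $b\in\R^m$, $\ip CX=\tr(CX)$, and $(\A X)_i=\ip{A_i}X$. The optimal value is $p_\star$.

The data of a large SDP are usually sparse or structured, so it is the solver that exhausts the memory. Ding, Yurtsever, Cevher, Tropp, and Udell~\cite{DYCTU} asked how much memory a solver really needs. They showed that $O(m+nr_\star)$ numbers suffice for a \emph{regular} SDP, meaning one with strong duality, unique primal and dual solutions, and strict complementarity; $r_\star$ is the rank of the solution. Their iteration count is polynomial in $1/\eps$, with constants that depend on the conditioning of the problem.

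Interior-point methods (IPMs) have the opposite profile. Their cost is logarithmic in $1/\eps$, and degeneracy does not affect their worst-case bounds. But they store an $n\times n$ slack matrix and an $m\times m$ Newton matrix.

Is quadratic memory the price of high accuracy? For convex sets that are known only through a separation oracle, it essentially is~\cite{Bla,YB}. This paper proves that for SDPs it is not.

\subsection{Standing Assumption}

Our only hypothesis is the normalization
\begin{equation}\label{eq:norm}
\|C\|\le1,\qquad \|A_i\|\le1\ \text{ for all } i,\qquad \text{\eqref{P} has an optimal solution of trace at most }1,
\end{equation}
where $\|\cdot\|$ is the operator norm. Any solvable SDP takes this form after rescaling, given a bound on the trace of one solution. The scale factors are absorbed into the accuracy $\eps$, so only their logarithms affect our costs. The map $\A$ need not have full rank, and the dual need not have a solution.

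\subsection{Optimal Storage}\label{sec:model}

The data are read-only and the output is write-only. We measure the remaining, working storage in two models.

In the \emph{arithmetic model}, which is that of~\cite{sketchy,DYCTU}, we count real numbers and flops (field operations, comparisons, and square roots). The data are reached through the oracles
\begin{equation}\label{eq:oracles}
u\mapsto Cu,\qquad (u,v)\mapsto\A(uv^\top),\qquad (u,y)\mapsto(\A^\top y)u,
\end{equation}
where $\A^\top y=\sum_iy_iA_i$. Their arguments and values already occupy $\Theta(m+n)$ numbers, so working storage $O(m+n)$ is optimal. A user who keeps an $n\times r$ output factor in memory needs $O(m+nr)$ numbers in total, which is the benchmark of~\cite{sketchy,DYCTU}.

In the \emph{bit model}, the entries of the data are integer multiples of $2^{-\beta}$, and we count the steps and the work-tape bits of a deterministic Turing machine. This model rules out any reliance on infinite precision.

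\subsection{From the Central Path to Storage Optimality}

The method of~\cite{DYCTU} reads the range of the primal solution from an approximate dual slack matrix $Z$, and regularity makes this step stable. On the central path, complementarity is an identity: $X=Z^{-1}/\eta$, where $\eta$ is the path parameter. A dual point and $\eta$ therefore describe a nearly optimal primal matrix completely. Three tasks remain.

First, we must follow the path without forming $Z^{-1}$ or the Newton matrix. We show that after an explicit diagonal scaling, a three-term recurrence lists $Z^{-1}$ as a sum of $n$ rank-one terms and never breaks down. Differentiating the recurrence gives a Hessian--vector product for the barrier with $O(n)$ oracle calls.

Second, we must extract a low-rank factor from the implicit matrix $X$. A local search over principal submatrices of $Z$ does this, and its state is a single subset of $\{1,\dots,n\}$.

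Third, $X$ may have large numerical rank when the SDP has many solutions. We then halve the rank repeatedly by block-diagonal transformations, each of which has only $O(m)$ nonzero entries.

\subsection{Main Results}

\begin{maintheorem}
Assume~\eqref{eq:norm}. A deterministic algorithm writes out a matrix $F\in\R^{n\times r}$ for which $FF^\top$ solves~\eqref{P} to accuracy $\eps$, together with a dual certificate.
\begin{enumerate}
\item In the arithmetic model, it stores $O(m+n)$ numbers and makes $O(n^{3/2}(m+\sqrt n)\log(mn/\eps))$ oracle calls.
\item In the bit model, it stores $O(m+n)$ words of $O(\beta+\log(mn/\eps))$ bits and runs in polynomial time.
\item The rank $r$ is at most the numerical rank of the nearly optimal set. Under strict complementarity, $r\le r_\star$ once the conditioning is included inside the logarithms.
\item With $O(n+m\log m)$ words and polynomial time, $r\le\sqrt{2m}+1$ for every SDP.
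\end{enumerate}
\end{maintheorem}

The formal statements are Theorems~\ref{thm:arith}, \ref{thm:bit}, and~\ref{thm:rank}, with Proposition~\ref{prop:rank}. Table~\ref{tab} compares them with earlier guarantees. These are worst-case complexity results. The fast recurrence behind the first item assumes exact arithmetic, and the bit-model implementation is slower by a polynomial factor that we have not optimized.

\begin{table}[t]
\centering\small
\caption{Storage and accuracy of SDP solvers. The last row excludes the $nr$ numbers of the output.}\label{tab}
\smallskip
\begin{tabular}{|l|l|l|l|}
\hline
Method & Storage & Cost in $\eps$ & Further conditions\\
\hline
Classical IPM~\cite{NN,HRVW} & $m^2+n^2$ & $\log(1/\eps)$ & none\\
Burer--Monteiro~\cite{CM} & $m+n\sqrt m$ & $\mathrm{poly}(1/\eps)$ & smoothed data\\
Approximate complementarity~\cite{DYCTU} & $m+nr$ & $\mathrm{poly}(1/\eps)$ & regularity\\
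SketchyCGAL~\cite{CGAL} & $m+nr$ & $\mathrm{poly}(1/\eps)$ & none\\
Linearly convergent methods~\cite{DG,WK} & $m+nr$ & $\log(1/\eps)$ & strict complementarity;\\
 & & & conditioning sets the rate\\
\hline
This paper & $m+n$ & $\log(1/\eps)$ & none\\
\hline
\end{tabular}
\end{table}

\subsection{Paper Organization}

Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:basics} fixes notation. Section~\ref{sec:path} analyzes the path-following method and the primal recovery without regard to storage. Sections~\ref{sec:arith} and~\ref{sec:bit} implement both in the two models. Section~\ref{sec:reduce} treats rank reduction, and Section~\ref{sec:concl} concludes.

\section{Related Work}\label{sec:related}

\subsection{Interior-Point Methods}

Polynomial-time IPMs for SDPs go back to Nesterov \& Nemirovskii~\cite{NN} and Alizadeh~\cite{Ali}. Our outer loop is a textbook short-step dual barrier method. Working on the dual side to exploit sparsity is the idea of Benson, Ye, \& Zhang~\cite{BYZ}. Krylov solvers have long been used to avoid storing the Newton matrix~\cite{TK,ZL}, typically alongside $n\times n$ matrices or their factorizations. Andersen, Dahl, \& Vandenberghe~\cite{ADV} evaluate barrier derivatives through recursions akin to sparse Cholesky factorization, so their storage depends on the fill-in.

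Song, Ye, \& Zhang~\cite{SYZ} gave a streaming IPM with $\widetilde O(m^2+n^2)$ space and asked whether $\widetilde O(m+n^2)$ is possible. We reach $O(m+n)$, but with many more passes over the data. The fastest known IPMs~\cite{JKLPS,SZ} use fast matrix multiplication on dense matrices. We do not compete with their running times.

\subsection{Storage-Efficient First-Order Methods}

Storage optimality was formulated in~\cite{sketchy}. SketchyCGAL~\cite{CGAL} achieves it for standard-form SDPs without regularity, by sketching the primal iterate, at a cost polynomial in $1/\eps$. Extreme point sampling~\cite{SNS} has a similar cost. Linear convergence with low storage is known for the spectral bundle method~\cite{DG} and for a structured class of SDPs~\cite{WK}. Both results use strict complementarity, and their rates deteriorate with the conditioning, so neither gives a polynomial-time algorithm.

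General-purpose methods face an obstruction. Blanchard~\cite{Bla} proved that feasibility problems with a separation oracle need polynomially many queries in $1/\eps$ when memory is linear. Yu \& Blanchard~\cite{YB} proved superpolynomial bounds at exponentially small accuracy for polynomially subquadratic memory. Our algorithm avoids these bounds by using the algebraic structure of the barrier.

\subsection{Factorization Methods}

Barvinok~\cite{Bar} and Pataki~\cite{Pat} showed that~\eqref{P} has a solution whose rank satisfies $r(r+1)/2\le m$. The method of Burer \& Monteiro~\cite{BM} optimizes over an $n\times p$ factor. It runs in smoothed polynomial time when $p$ is somewhat larger than $\sqrt{2m}$~\cite{CM}, and it can fail for smaller $p$ even on regular problems~\cite{WW}. It thus needs storage of order $n\sqrt m$. The usual constructive proof of the rank bound also stores the whole factor. Section~\ref{sec:reduce} uses the elimination step from that proof, but never holds the factor.

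\subsection{Linear Algebra in Small Space}

The closest precedent in the bit model is due to Liu, Nguyen, \& Yang~\cite{LNY}. They solve linear systems in linear space by randomized modular arithmetic, and they apply this to linear programs, where the slack is just a vector. Our Lemma~\ref{lem:det} is a slow deterministic version of the same modular idea. Kelner~\cite{Kel} recently brought the bit complexity of sparse linear systems close to the exact-arithmetic cost of conjugate gradients.

We borrow several other ideas. The expansion of an inverse in conjugate directions is due to Hestenes \& Stiefel~\cite{HS}, and derivatives of that iteration are studied in~\cite{GTTT}. Random diagonal scalings are a standard way to obtain a cyclic vector over finite fields~\cite{CEKSTV}; Lemma~\ref{lem:scale} is an explicit version for positive-definite matrices. Locally maximal determinants are the basis of rank-revealing factorizations~\cite{Pan,GM}.

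\section{Basics and Notation}\label{sec:basics}

\subsection{Notation}

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, while $\|\cdot\|_F$ and $\|\cdot\|_*$ are the Frobenius and nuclear norms. Eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are in decreasing order. We put $N=n+1$ and $[n]=\{1,\dots,n\}$. For $J\subseteq[n]$, the principal submatrix of $Z$ on $J$ is $Z_J$, and $Z_J^-$ is its inverse padded with zeros to size $n\times n$. An empty matrix has determinant one. By~\eqref{eq:norm}, we have $|b_i|\le1$, $|p_\star|\le1$, and $\|\A X\|\le\sqrt m\,\|X\|_*$.

Throughout, $\eps$ and $\delta$ are powers of two with $0<\delta\le\eps/4\le1/4$. The first is the target accuracy. The second is an internal accuracy, and one may always take $\delta=\eps/4$.

\subsection{Quality of Solutions}

We call $X$ an \emph{$\eps$-solution} if
\[
X\succeq0,\qquad \tr X\le1+\eps,\qquad \|\A X-b\|\le\eps,\qquad \ip CX\le p_\star+\eps .
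\]
For $x=(y,t)\in\R^m\times\R$, define
\[
Z(x)=C-\A^\top y+tI,\qquad S(x)=\diag(Z(x),t).
\]
Suppose $S(x)\succeq0$. Pairing $Z(x)$ with an optimal solution of trace at most one gives
\begin{equation}\label{eq:weak}
b^\top y-t\le p_\star .
\end{equation}
We say that $x$ \emph{certifies} the $\eps$-solution $X$ if $S(x)\succeq0$ and $\ip CX-(b^\top y-t)\le\eps$.

\subsection{Numerical Rank}

The \emph{numerical rank of the nearly optimal set} is
\[
r(\eps,\delta)=\max_{X\text{ a $\delta$-solution}}\ \#\Big\{j:\lambda_j(X)\ge\frac{\eps}{16mn^2}\Big\}\le n .
\]
Let $r_\star$ be the largest rank of an optimal solution of~\eqref{P}.

\begin{proposition}\label{prop:rank}
\textup{(a)} For every $\eps$, we have $r(\eps,\delta)\le r_\star$ for all sufficiently small $\delta$.

\textup{(b)} Suppose that $Z_\star=C-\A^\top y_\star\succeq0$ and $b^\top y_\star=p_\star$. Let $Z_\star$ have nullity $k<n$ and smallest positive eigenvalue $\lambda_\star$. Then
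\[
\delta<\frac{\eps\lambda_\star}{16mn^2(1+\|y_\star\|)}\quad\text{implies}\quad r(\eps,\delta)\le k .
\]
If strict complementarity holds for $Z_\star$, then $k=r_\star$.
\end{proposition}

The proof is in Appendix~\ref{app}. All our costs depend on $\delta$ through $\log(1/\delta)$, so the conditioning in (b) enters only through its logarithm.

\subsection{Self-Concordance}

Put $\sigma=\delta^2/16$. For $\eta>0$, on the domain $S(x)\succ0$, define
\begin{equation}\label{eq:f}
f_\eta(x)=\eta\Big(t-b^\top y+\frac\sigma2\|y\|^2\Big)+\phi(x),\qquad \phi(x)=-\log\det S(x).
\end{equation}
Write $\|h\|_x^2=h^\top\nabla^2f_\eta(x)h$. For $h=(h_y,h_t)$ and $S=S(x)$,
\begin{equation}\label{eq:hess}
\|h\|_x^2=\eta\sigma\|h_y\|^2+\big\|S^{-1/2}(S(x+h)-S)S^{-1/2}\big\|_F^2\ \ge\ \eta\sigma\|h_y\|^2+h_t^2/t^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:sandwich}
(1-\rho)S(x)\preceq S(x+h)\preceq(1+\rho)S(x)\qquad\text{for }\rho=\|h\|_x .
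\end{equation}
Let $\nu_\eta(x)$ be the Newton decrement, that is, the norm $\|\cdot\|_x$ of the Newton step. The function $f_\eta$ is self-concordant, so the following hold~\cite[Section~4.1]{Nes} whenever $\nu=\nu_\eta(x)<1$.
\begin{itemize}
\item[(S1)] There is a minimizer $x_\eta$ of $f_\eta$, and $\|x-x_\eta\|_x\le\nu/(1-\nu)$.
\item[(S2)] The Newton step leads to a point $x^+$ of the domain with $\nu_\eta(x^+)\le(\nu/(1-\nu))^2$.
\item[(S3)] If $\rho=\|\tilde x-x\|_x\le1/2$, then $\tilde x$ is in the domain and $\nu_\eta(\tilde x)\le\nu+6\rho$.
\end{itemize}
Item (S3) follows from the standard bounds $(1-\rho)^2\nabla^2f_\eta(x)\preceq\nabla^2f_\eta(\tilde x)\preceq(1-\rho)^{-2}\nabla^2f_\eta(x)$. Integrating them along the segment gives $\nu_\eta(\tilde x)\le(\nu+\rho/(1-\rho))/(1-\rho)$.

\section{The Dual Path and Primal Recovery}\label{sec:path}

The shift $t$ and the quadratic term in~\eqref{eq:f} give every SDP a central path with an explicit starting point. Along this path, all relevant quantities are bounded by
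\[
K=(2mn/\delta)^c ,
\]
where $c\ge1$ is the absolute constant in Lemma~\ref{lem:bounds}.

\begin{algo}[Dual path following]\label{alg:path}\leavevmode
\begin{enumerate}
\item Let $\eta$ and $\gamma$ be the largest powers of two not exceeding $\sigma/(400m)$ and $1/(10\sqrt N)$, respectively. Set $x=(0,N/\eta)$.
\item While $\eta<2N/\delta$, replace $\eta$ by a number in $[(1+\gamma/2)\eta,(1+\gamma)\eta]$ and take one Newton step for $f_\eta$.
\item Take $\lceil\log_2K\rceil$ more Newton steps. Return $x$ and $\eta$.
\end{enumerate}
\end{algo}

\begin{algo}[Primal recovery]\label{alg:rec}
Given $Z=Z(x)$ and $\eta$, put $\tau=\eps/(8mn)$ and
\[
\Phi(J)=(\eta\tau)^{|J|-n}\det Z_J/\det Z .
\]
\begin{enumerate}
\item Start from $J=[n]$. While inserting or deleting one index multiplies $\Phi(J)$ by more than $2$, make such a move.
\item Insert the missing indices into $J$ in increasing order. After inserting $i$, compute $u=Z_J^-e_i$ and write $u/\sqrt{\eta u_i}$ as the next column of $F$.
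\end{enumerate}
\end{algo}

\subsection{Analysis of Algorithm~\ref{alg:path}}

\begin{theorem}\label{thm:path}
Suppose that every Newton step is computed with Euclidean error at most $\xi=\delta/(600K\sqrt m)$. Then Algorithm~\ref{alg:path} takes $O(\sqrt n\log(mn/\delta))$ Newton steps, and $\nu_\eta(x)\le1/4$ before and after each of them. At termination, $X=Z(x)^{-1}/\eta$ is a $\delta$-solution certified by $x$.
\end{theorem}

We first describe the exact central points and then bound the points near them.

\subsubsection{Central Points}

\begin{lemma}\label{lem:center}
If $x_\eta=(y_\eta,t_\eta)$ minimizes $f_\eta$, then $X_\eta=Z(x_\eta)^{-1}/\eta$ satisfies
\begin{gather*}
\A X_\eta=b-\sigma y_\eta,\qquad \tr X_\eta+\frac1{\eta t_\eta}=1,\\
\ip C{X_\eta}-(b^\top y_\eta-t_\eta)=\frac N\eta-\sigma\|y_\eta\|^2,\qquad \sigma\|y_\eta\|^2\le2+\frac N\eta .
\end{gather*}
\end{lemma}

\begin{proof}
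With $Z=Z(x)$, the gradient is
\begin{equation}\label{eq:grad}
\nabla f_\eta(x)=\big(\eta(\sigma y-b)+\A(Z^{-1}),\ \ \eta-\tr Z^{-1}-1/t\big).
\end{equation}
Setting it to zero gives the first two identities. Substituting them into $\ip{Z(x_\eta)}{X_\eta}=n/\eta$ gives the third. The last claim follows from the third, \eqref{eq:weak}, $p_\star\le1$, and $\ip C{X_\eta}\ge-1$.
\end{proof}

\subsubsection{Polynomial Bounds near the Path}

\begin{lemma}\label{lem:bounds}
There is an absolute constant $c\ge1$ with the following property. If $\sigma/(800m)\le\eta\le4N/\delta$ and $\nu_\eta(x)\le1/4$, then $\|x\|\le K$, and the eigenvalues of $S(x)$ and $\nabla^2f_\eta(x)$ lie in $[1/K,K]$.
\end{lemma}

\begin{proof}
Say that a quantity is \emph{moderate} if it is at most $(2mn/\delta)^{O(1)}$. The numbers $\eta$, $1/\eta$, and $1/\sigma$ are moderate. By (S1), the minimizer $x_\eta$ exists and $\|x-x_\eta\|_x\le1/3$. Lemma~\ref{lem:center} shows that $\|y_\eta\|$ is moderate, that $0<t_\eta\le N/\eta+1+\sqrt m\|y_\eta\|$, and that $\tr S(x_\eta)^{-1}=\eta$. Hence $\|S(x_\eta)\|$ and $\|S(x_\eta)^{-1}\|$ are moderate.

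By~\eqref{eq:sandwich}, so are $\|S(x)\|$ and $\|S(x)^{-1}\|$, and in particular $t$ and $1/t$. By~\eqref{eq:hess}, $\eta\sigma\|y-y_\eta\|^2\le1/9$, so $\|x\|$ is moderate. Finally, \eqref{eq:hess} places the eigenvalues of the Hessian between $\min\{\eta\sigma,t^{-2}\}$ and $\eta\sigma+N(m+1)\|S(x)^{-1}\|^2$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:path}}

The parameter $\eta$ stays in the range of Lemma~\ref{lem:bounds}, and the count of steps is immediate. We show that $\nu_\eta(x)\le1/8$ at the start and after every Newton step.

\emph{Initial point.} Here $t=N/\eta$ and $\eta\le1$, so $t-1\ge n/\eta$ and $\tr Z^{-1}\le n/(t-1)\le\eta$. Each of the first $m$ entries of~\eqref{eq:grad} is thus at most $2\eta$ in magnitude. The last entry is $\sum_j\big(1/t-1/(t+\lambda_j(C))\big)$, of magnitude at most $n/(t(t-1))\le\eta/t$. By~\eqref{eq:hess},
\[
\nu_\eta(x)^2\le4m\eta/\sigma+\eta^2\le1/64 .
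\]

\emph{One iteration.} Let $\eta'=(1+\gamma')\eta$ with $0\le\gamma'\le\gamma$. Then
\[
\nabla f_{\eta'}=(1+\gamma')\nabla f_\eta-\gamma'\nabla\phi,\qquad \nabla^2f_{\eta'}\succeq\nabla^2f_\eta\succeq\nabla^2\phi .
\]
Cauchy--Schwarz gives $|\nabla\phi^\top h|\le\sqrt N\,(h^\top\nabla^2\phi\,h)^{1/2}$. Therefore $\nu_{\eta'}(x)\le(1+\gamma)/8+\gamma\sqrt N<1/4$. By (S2), an exact Newton step reduces the decrement to at most $1/9$. At the resulting point, Lemma~\ref{lem:bounds} bounds the local norm of the error by $\sqrt K\xi$. By (S3), the error raises the decrement by at most
\[
e:=6\sqrt K\xi=\frac{\delta}{100\sqrt{mK}}<\frac18-\frac19 .
\]

\emph{Final steps.} For $\nu\le1/8$ we have $(\nu/(1-\nu))^2\le\nu/6$, so each step in line~3 replaces $\nu$ by at most $\nu/6+e$. Since $K\ge2m/\delta\ge8$, after $\lceil\log_2K\rceil$ steps we have $\nu\le2e$. By (S1), $\rho:=\|x-x_\eta\|_x\le4e$. Lemma~\ref{lem:bounds} then gives $\|x-x_\eta\|\le\delta/(25\sqrt m)$. Inverting~\eqref{eq:sandwich} gives $-\rho X_\eta\preceq X-X_\eta\preceq\rho X_\eta$, whence
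\[
\|X-X_\eta\|_*\le\rho\tr X_\eta\le\delta/(25\sqrt m).
\]
Now $N/\eta\le\delta/2$, so Lemma~\ref{lem:center} yields
\[
\tr X_\eta\le1,\qquad \|\A X_\eta-b\|\le\sqrt{3\sigma}\le\delta/2,\qquad \ip C{X_\eta}-(b^\top y_\eta-t_\eta)\le\delta/2 .
\]
Passing from $(X_\eta,x_\eta)$ to $(X,x)$ changes each of these three quantities by at most $\delta/25+\delta/16$. Together with~\eqref{eq:weak}, this proves the theorem.\qed

\subsection{Analysis of Algorithm~\ref{alg:rec}}

\begin{theorem}\label{thm:rec}
Let $X=Z(x)^{-1}/\eta$ be a $\delta$-solution certified by $x$. Algorithm~\ref{alg:rec} makes at most $r(\eps,\delta)\log_2(2/\tau)$ moves and writes at most $r(\eps,\delta)$ columns. Moreover, $FF^\top$ is an $(\eps/2)$-solution certified by $x$.
\end{theorem}

\begin{proof}
Put $P=[n]\setminus J$. Jacobi's identity for complementary minors gives $\Phi(J)=\det(X_P)/\tau^{|P|}$. By interlacing and $\|X\|\le2$,
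\[
\Phi(J)\le\prod_j\max\{1,\lambda_j(X)/\tau\}\le(2/\tau)^{r(\eps,\delta)} .
\]
The search starts from $\Phi=1$, so this bounds the number of moves. A move multiplies $\Phi$ by
\begin{equation}\label{eq:moves}
\begin{aligned}
&(Z_J^-)_{ii}/(\eta\tau)&&\text{if it deletes }i\in J,\\
&\tau\,((X_P)^{-1})_{ii}=\eta\tau\,(Z-ZZ_J^-Z)_{ii}&&\text{if it inserts }i\in P .
\end{aligned}
\end{equation}
Let $J$ be the set at which the search stops, so that all these factors are at most $2$.

The second line of~\eqref{eq:moves} gives $\tr (X_P)^{-1}\le2n/\tau$. Every eigenvalue of $X_P$ is therefore at least $\tau/(2n)=\eps/(16mn^2)$. By interlacing, $|P|\le r(\eps,\delta)$, and $|P|$ is the number of columns.

For any set $J'$, any $i\in J'$, and $u=Z_{J'}^-e_i$, block inversion gives $Z_{J'}^--Z_{J'\setminus\{i\}}^-=uu^\top/u_i$. Summing over the insertions in line~2, we find
\[
X-FF^\top=Z_J^-/\eta\succeq0 .
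\]
By the first line of~\eqref{eq:moves}, this matrix has trace at most $2n\tau=\eps/(4m)$. Removing it from $X$ lowers the trace and changes the residual norm and the objective by at most $\eps/4$. Since $\delta\le\eps/4$, the claim follows.
\end{proof}

\begin{remark}[Choosing the rank]
No rank parameter is needed, and the number of columns is known before any is written. A user with a rank budget of at least $r_\star$ can square $\delta$ and repeat until the budget is met. This terminates by Proposition~\ref{prop:rank}.
\end{remark}

\begin{remark}[Distance to the solution]
Suppose the SDP is regular, with solution $X_\star$. Every $\eps$-solution $X$ has $\ip{Z_\star}X\le(1+\|y_\star\|)\eps$; see Appendix~\ref{app}. As shown in~\cite{DYCTU}, such an $X$ lies within $O(\sqrt\eps)$ of its compression to the null space of $Z_\star$, and $\A$ is injective on symmetric matrices supported there. Hence $\|FF^\top-X_\star\|_F=O(\sqrt\eps)$. The data-dependent constant now affects the running time only through its logarithm.
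\end{remark}

\section{Computational Aspects: Exact Arithmetic}\label{sec:arith}

\begin{theorem}\label{thm:arith}
Assume~\eqref{eq:norm}. In the arithmetic model, Algorithms~\ref{alg:path} and~\ref{alg:rec} can be implemented with working storage $O(m+n)$, with
\[
O\Big(n\big(m\sqrt n+r(\eps,\delta)\big)\log(mn/\delta)\Big)
\]
calls to the oracles~\eqref{eq:oracles}, and with $O(m+n)$ further flops per call. They return a factor $F$ with at most $r(\eps,\delta)$ columns such that $FF^\top$ is a certified $\eps$-solution.
\end{theorem}

Suppose the oracles cost $O(m+n)$ flops. A Newton step then costs $O(mn(m+n))=O(m^3+n^3)$ flops, no more than the two dense Cholesky factorizations in a conventional step. For the Max-Cut SDP on a graph with $O(n)$ edges, the total is $O(n^{3.5}\log(n/\eps))$ flops, as for the classical IPM~\cite{HRVW}. The storage drops from $\Theta(n^2)$ to $O(n)$.

The proof occupies the rest of this section.

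\subsection{A Scaling That Prevents Breakdown}

A Krylov recurrence stops early when the matrix has a repeated eigenvalue. Restarting it would require storing the basis found so far. The next lemma removes this difficulty.

\begin{lemma}\label{lem:scale}
Let $Z$ be a symmetric $k\times k$ matrix with eigenvalues in $[1/K,K]$. Put $s=1/(2kK^2)$, $E=\diag(s,s^2,\dots,s^k)$, and $M=EZE$. Then $\mathbf 1,M\mathbf 1,\dots,M^{k-1}\mathbf 1$ span $\R^k$, where $\mathbf 1$ is the all-ones vector.
\end{lemma}

\begin{proof}
We have $E^2/K\preceq M\preceq KE^2$, so $\lambda_j(M)\in[s^{2j}/K,Ks^{2j}]$. These intervals are disjoint, so the eigenvalues are simple. Let $w$ be a unit eigenvector for $\lambda_j(M)$. The same inequalities and their inverses give
\[
w^\top E^2w\le K\lambda_j(M)\le K^2s^{2j},\qquad w^\top E^{-2}w\le K/\lambda_j(M)\le K^2s^{-2j}.
\]
The first bound implies $\sum_{i<j}w_i^2\le K^2s^2$, and the second implies $\sum_{i>j}w_i^2\le K^2s^2$. Thus $\sum_{i\ne j}w_i^2\le1/(2k)$, and
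\[
\sum_{i\ne j}|w_i|\le\sqrt{\frac{k-1}{2k}}<\frac1{\sqrt2}\le|w_j| .
\]
So $\mathbf 1$ is not orthogonal to any eigenvector. As the eigenvalues are simple, $\mathbf 1$ is a cyclic vector.
\end{proof}

\subsection{Streaming the Inverse and Its Derivative}

\begin{lemma}\label{lem:stream}
Let $Z$ be as in Lemma~\ref{lem:scale}, and let $D$ be symmetric. With $O(k)$ storage, we can generate one at a time triples $(v_j,u_j,c_j)\in\R^k\times\R^k\times\R$, for $j=1,\dots,k$, such that
\begin{equation}\label{eq:stream}
Z^{-1}=\sum_{j=1}^k\frac{v_jv_j^\top}{c_j},\qquad Z^{-1}DZ^{-1}=\frac12\sum_{j=1}^k(u_jv_j^\top+v_ju_j^\top).
\end{equation}
Each triple costs $O(1)$ products with $Z$ and $D$ and $O(k)$ further flops.
\end{lemma}

\begin{proof}
Starting from $p_1=\mathbf 1$, run the recurrence
\begin{equation}\label{eq:rec}
q_j=Mp_j,\qquad c_j=p_j^\top q_j,\qquad p_{j+1}=q_j-\frac{q_j^\top q_j}{c_j}\,p_j-\frac{c_j}{c_{j-1}}\,p_{j-1},
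\end{equation}
omitting the last term for $j=1$. This is the Lanczos process in the inner product $p^\top Mp'$, for which $M$ is self-adjoint. As long as $c_1,\dots,c_j\ne0$, the vectors $p_1,\dots,p_{j+1}$ are $M$-orthogonal, and $p_{j+1}$ is a monic polynomial of degree $j$ in $M$ applied to $\mathbf 1$. By Lemma~\ref{lem:scale} and induction, $p_1,\dots,p_k$ are nonzero and every $c_j$ is positive. These vectors form an $M$-orthogonal basis, so $M^{-1}=\sum_jp_jp_j^\top/c_j$. Since $Z^{-1}=EM^{-1}E$, the first identity holds with $v_j=Ep_j$.

Now replace $Z$ by $Z+\omega D$, keeping $E$ and $p_1$ fixed. All quantities in~\eqref{eq:rec} are rational functions of $\omega$, and the $c_j$ stay positive near $\omega=0$. So the first identity persists there. Differentiate it at $\omega=0$, writing a dot for the derivative. The left side becomes $-Z^{-1}DZ^{-1}$, and we obtain the second identity with
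\[
u_j=\frac{\dot c_j}{c_j^2}\,v_j-\frac2{c_j}\,E\dot p_j .
\]
The derivatives are computed alongside~\eqref{eq:rec}. We have $\dot p_1=0$ and $\dot q_j=EDEp_j+M\dot p_j$, and $\dot c_j$ and $\dot p_{j+1}$ follow from the product and quotient rules. Only the quantities with the two latest indices are kept.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arith}}

By Theorem~\ref{thm:path} and Lemma~\ref{lem:bounds}, every slack matrix $Z=Z(x)$ that we meet has eigenvalues in $[1/K,K]$. So do its principal submatrices. A product with any of them costs two oracle calls. We refer to one run of Lemma~\ref{lem:stream} as a \emph{pass}.

\emph{Newton steps.} The gradient~\eqref{eq:grad} needs $\A(Z^{-1})$ and $\tr Z^{-1}$. For a direction $h=(h_y,h_t)$, put $D=h_tI-\A^\top h_y$. Then
\[
\nabla^2f_\eta(x)h=\big(\eta\sigma h_y-\A(Z^{-1}DZ^{-1}),\ \ \tr(Z^{-1}DZ^{-1})+h_t/t^2\big).
\]
The matrices $A_i$ are symmetric, so~\eqref{eq:stream} gives
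\[
\A(Z^{-1})=\sum_j\A(v_jv_j^\top)/c_j,\qquad \A(Z^{-1}DZ^{-1})=\sum_j\A(u_jv_j^\top),
\]
and similarly for the traces. We accumulate these sums as the triples appear. The gradient and each Hessian--vector product thus cost one pass, which is $O(n)$ oracle calls in storage $O(m+n)$. The conjugate gradient method solves the Newton system exactly with at most $m+1$ such products and $O(m)$ more storage. Hence Algorithm~\ref{alg:path} makes $O(mn^{3/2}\log(mn/\delta))$ calls.

\emph{Recovery.} Make one pass for $Z_J$, padding the vectors with zeros. It gives
\[
(Z_J^-)_{ii}=\sum_j(v_j)_i^2/c_j,\qquad (ZZ_J^-Z)_{ii}=\sum_j(Zv_j)_i^2/c_j
\]
for all $i$ at once. The diagonal of $Z$ costs $O(n)$ further calls. So all the factors~\eqref{eq:moves} are available after $O(n)$ calls. Each output column also takes one pass, because $Z_J^-e_i=\sum_jv_j(v_j)_i/c_j$. Theorem~\ref{thm:rec} bounds the numbers of moves and columns and gives the quality of $F$.\qed

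\section{Computational Aspects: Finite Precision}\label{sec:bit}

The recurrence~\eqref{eq:rec} cannot be trusted in floating point. We now show that the storage bound does not depend on it. Define the word length
\[
L=\beta+\lceil\log_2(mn/\delta)\rceil .
\]
A \emph{short} number is an integer multiple of $2^{-O(L)}$ of magnitude $2^{O(L)}$. \emph{Polynomial time} means polynomial in $m$, $n$, and $L$.

\begin{theorem}\label{thm:bit}
Assume~\eqref{eq:norm}. In polynomial time and with $O((m+n)L)$ bits of working storage, a deterministic Turing machine writes a factor $F$ with short entries and at most $r(\eps,\delta)$ columns such that $FF^\top$ is a certified $\eps$-solution.
\end{theorem}

Call a matrix \emph{implicit} if a deterministic polynomial-time subroutine returns any requested entry. We will nest such subroutines only to constant depth. Their storage costs then add, and the time stays polynomial.

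\subsection{Determinants of Implicit Matrices}

\begin{lemma}\label{lem:det}
Let $T$ be an implicit $k\times k$ matrix with short entries, where $k$ is polynomial in $m$ and $n$. Its determinant can be computed exactly in polynomial time with $O(kL)$ bits beyond those of the subroutine. Within the same bounds, we can test a symmetric $T$ for positive definiteness. We can also approximate to accuracy $2^{-O(L)}$ any entry of $T^{-1}$, of $T^{-1}g$ for a short vector $g$, or of the Cholesky factor of $T$, when these exist.
\end{lemma}

\begin{proof}
Scale $T$ to an integer matrix with entries of $O(L)$ bits. By Hadamard's inequality, its determinant has $O(kL)$ bits.

Let $p>k$ be a prime of $O(L)$ bits. For each $i$, compute $Te_i,T^2e_i,\dots,T^ke_i$ modulo $p$ in turn, keeping only the latest vector. Add their $i$th entries to $k$ accumulators. This yields $\tr T^j\bmod p$ for $j\le k$. Newton's identities, which divide only by $1,\dots,k$, then give $\det T\bmod p$. The storage is $O(kL)$ bits.

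Do this for successive primes above $k$, merging each residue into the previous ones by the Chinese remainder theorem. Stop once the modulus exceeds twice Hadamard's bound. At most $O(kL)$ primes are used, so each has $O(L)$ bits, and the modulus has $O(kL)$ bits.

Sylvester's criterion and Cramer's rule reduce the next three tasks to determinants. An entry of the Cholesky factor is a minor divided by the square root of a product of two leading minors. Quotients and square roots of $O(kL)$-bit integers can be approximated in $O(kL)$ bits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bit}}

We keep $\eta$ and $x$ short. The interval in line~2 of Algorithm~\ref{alg:path} allows this for $\eta$. For $x$, it is allowed by the bound $\|x\|\le K$ and the tolerance $\xi$, since $\log(K/\xi)=O(L)$. The matrix $Z(x)$ is then implicit with short entries.

\emph{Newton steps.} By Lemma~\ref{lem:det}, any entry of $Z(x)^{-1}$ is available to accuracy $2^{-O(L)}$ with $O(nL)$ bits. Each entry of the gradient $g$ or the Hessian $H$ is a sum of polynomially many products of a bounded number of factors. The factors are entries of $Z(x)^{-1}$, data, $y_i$, $1/t$, $\eta$, and $\sigma$, all of magnitude $2^{O(L)}$. So for any fixed $c'$ we have implicit short approximations $\hat g$ and $\hat H$ with entrywise error $2^{-c'L}$.

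We know that $\|H^{-1}\|\le K$ and $\|g\|\le\sqrt K\,\nu_\eta(x)\le\sqrt K$. For a large enough absolute constant $c'$, it follows that $\hat H$ is invertible and $\|\hat H^{-1}\hat g-H^{-1}g\|\le\xi/2$. Apply Lemma~\ref{lem:det} to $\hat H$ to compute the $m+1$ entries of $\hat H^{-1}\hat g$ with total error at most $\xi/2$. This takes $O(mL)$ further bits, and Theorem~\ref{thm:path} applies.

\emph{Recovery.} The moves in Algorithm~\ref{alg:rec} are decided exactly by comparing principal minors of $Z(x)$. There are $O(nL)$ moves. Once $x$, $\eta$, and $J$ are stored, Lemma~\ref{lem:det} gives any entry of the exact factor $F$ to accuracy $2^{-O(L)}$. Since $\|F\|_F^2\le2$, we obtain an implicit matrix $F_0$ with short entries and
\begin{equation}\label{eq:F0}
\|F_0F_0^\top-FF^\top\|_*\le\eps/(8m).
\end{equation}
By Theorem~\ref{thm:rec}, $F_0F_0^\top$ is a certified $\eps$-solution. We write out $F_0$ and $x$.\qed

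\section{Rank Reduction without Storing the Factor}\label{sec:reduce}

The numerical rank can be as large as $n$ when~\eqref{P} has many solutions. Without strict complementarity, it can also exceed $r_\star$ until $\delta$ is extremely small; compare the error bounds of Sturm~\cite{Stu}. The next theorem gives a rank bound that holds in all cases.

\begin{theorem}\label{thm:rank}
Assume~\eqref{eq:norm}. In polynomial time and with $O((n+m\log(2m))L)$ bits of working storage, a deterministic Turing machine writes a factor $F\in\R^{n\times r}$ such that $FF^\top$ is a certified $\eps$-solution,
\[
r\le r(\eps,\delta),\qquad\text{and}\qquad r(r+1)/2\le m+3 .
\]
In particular, $r\le\sqrt{2m}+1$.
\end{theorem}

For Max-Cut, the machine holds $O(n\log n)$ words while it writes a factor with up to about $\sqrt2\,n^{3/2}$ entries.

The idea is to mix the columns of the factor only within blocks. With $k$ columns and blocks of size about $m/k$, a mixing matrix has $O(m)$ entries. Yet it has enough freedom to discard half of the columns while preserving all the constraints.

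\subsection{One Round of Elimination}

\begin{lemma}\label{lem:round}
Partition $[k]$ into blocks of sizes $k_1,\dots,k_\ell$, and put $V=\sum_jk_j^2$. Let $B_1,\dots,B_h$ be symmetric $k\times k$ matrices with $\|B_i\|\le2$ and $B_h=I$, whose entries are implicitly available to any accuracy $2^{-O(L)}$. Suppose that $k$ and $h$ are polynomial in $m$ and $n$, and that $2^{-O(L)}\le\zeta\le1$. In polynomial time and with $O(VL)$ further bits, we can compute a block-diagonal matrix $G$ with short entries and blocks of size $k_j\times r_j$, where $r_j\le k_j$, such that
\[
\sum_j\frac{r_j(r_j+1)}2\le h\qquad\text{and}\qquad|\ip{B_i}{GG^\top-I}|\le\zeta\quad\text{for all }i .
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the largest power of two not exceeding $\zeta/(2kh)^{c'}$, where $c'$ is a large absolute constant. We write $O_*(\omega)$ for a quantity whose norm is at most $\omega$ times a fixed polynomial in $k$ and $h$, independent of $c'$.

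Start from $G=I$. While $v:=\sum_jr_j(r_j+1)/2$ exceeds $h$, we remove one column and change each $\ip{B_i}{GG^\top}$ by $O_*(\omega)$. For large $c'$, this change is at most $\zeta/k$. There are at most $k$ removals, which gives the claim. Since $B_h=I$, it also follows by induction that $\|G\|_F^2\le2k$ throughout. It remains to describe a removal.

\emph{A nearly null direction.} For $z\in\R^v$, let $\Delta(z)$ be the symmetric block-diagonal matrix, with blocks of sizes $r_j$, whose upper-triangular entries are $z$. Define the $h\times v$ matrix $W$ by $(Wz)_i=\ip{G^\top B_iG}{\Delta(z)}$. Let $\hat W$ be an implicit short approximation with entrywise error at most $\omega$, and set
\[
\Pi=\omega^2(\omega^2I+\hat W^\top\hat W)^{-1}.
\]
Then $\|\Pi\|\le1$ and $\|\hat W\Pi\|\le\omega/2$. Since $v>h$, the matrix $\hat W$ has a nontrivial kernel, and so $\tr\Pi\ge1$. Some diagonal entry of $\Pi$ is therefore at least $1/v$. Using Lemma~\ref{lem:det}, approximate the entries of $\Pi$ to within $\omega$, and let $z$ be the approximate column with the largest diagonal entry. With $\Delta=\Delta(z)$, we have
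\[
\frac1{2v}\le\|\Delta\|\le2k,\qquad Wz=O_*(\omega).
\]

\emph{A step to the boundary.} By bisection, find the least integer multiple $\theta$ of $\omega$ for which both $\theta I-\Delta$ and $\theta I+\Delta$ are positive definite. One of the matrices $(\theta-\omega)I\pm\Delta$ is not positive definite. After replacing $z$ by $-z$ if necessary, the matrix $T=\theta I-\Delta$ therefore satisfies
\[
0\prec T\preceq2\theta I,\qquad\lambda_{\min}(T)\le\omega,\qquad\theta\ge1/(2v).
\]

\emph{Dropping a column.} Choose $a$ to maximize $(T^{-1})_{aa}$, so that $(T^{-1})_{aa}\ge1/(k\omega)$. Order $a$ last in its block, and consider the Cholesky factor of $T$, which is block diagonal. Its column with index $a$ equals $e_a/\sqrt{(T^{-1})_{aa}}$. Let $U$ be the factor without this column. Then $\|UU^\top-T\|\le k\omega$ and $\|U\|^2\le2\theta$. Let $G'$ be a short approximation of $GU/\sqrt\theta$ with the same block structure and entrywise error at most $\omega$. Then
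\[
G'G'^\top=GG^\top-G\Delta G^\top/\theta+O_*(\omega).
\]
Since $\ip{B_i}{G\Delta G^\top}=(Wz)_i$ and $1/\theta\le2k^2$, each $\ip{B_i}{GG^\top}$ changes by $O_*(\omega)$ when $G'$ replaces $G$.

We store only $G$, $z$, $U$, and $G'$, each of which consists of at most $V$ short numbers. Lemma~\ref{lem:det} is applied to matrices of order at most $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

Compute the implicit factor $F_0$ of~\eqref{eq:F0}. It has at most $r(\eps,\delta)$ columns, and there is nothing to do if it has none. Put
\[
h=m+3,\qquad R=\lceil\log_2(64h)\rceil,\qquad\zeta=\eps/(8mR).
\]
We construct $F_j=F_0G_1\cdots G_j$ in rounds, storing only the matrices $G_1,\dots,G_j$.

\emph{The rounds.} Suppose that $F_j$ has $k$ columns. Put $s=\lceil16h/k\rceil$ and split the columns into $\ell=\lceil k/s\rceil$ blocks of size at most $s$, so that $V\le ks\le16h+k$. Obtain $G_{j+1}$ by applying Lemma~\ref{lem:round} to the $h$ matrices
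\[
F_j^\top A_1F_j,\ \dots,\ F_j^\top A_mF_j,\quad F_j^\top CF_j,\quad F_j^\top F_j,\quad I .
\]
If $\ell=1$, then the number $r$ of remaining columns satisfies $r(r+1)/2\le h$, and we stop. Otherwise $s<k$, so $\ell\le2k/s\le k^2/(8h)$. By Cauchy--Schwarz, the number of remaining columns is
\[
\sum_ir_i\le\Big(\ell\sum_ir_i^2\Big)^{1/2}\le\sqrt{2h\ell}\le k/2 .
\]
If $k\ge16h$, then $s=1$ and at most $h$ columns remain. So only the first round can have $k\ge16h$, and there are at most $R$ rounds.

\emph{Accuracy.} A round changes each of $\ip{A_i}{F_jF_j^\top}$, $\ip C{F_jF_j^\top}$, and $\tr(F_jF_j^\top)$ by at most $\zeta$. In particular, $\|F_j\|_F^2\le2$ throughout, so the norm hypothesis of Lemma~\ref{lem:round} holds. We round the last factor to short entries, changing these quantities by at most $\eps/(8m)$. Together with~\eqref{eq:F0}, they differ by at most $3\eps/(8m)$ from their values at the certified $(\eps/2)$-solution of Theorem~\ref{thm:rec}. The output is thus a certified $\eps$-solution. No round increases the number of columns.

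\emph{Storage and time.} Each $G_j$ has $O(h)$ nonzero entries. This includes a first round with $k\ge16h$, which needs $O(nL)$ bits while it runs and leaves at most $h$ nonzero entries. All the $G_j$ together occupy $O(hRL)$ bits.

To find an entry in column $a$ of $F_j$, evaluate $G_1(G_2(\cdots(G_je_a)))$ exactly from right to left, and take its inner product with a row of $F_0$. Each intermediate vector has at most $16h$ nonzero entries of $O(RL)$ bits, and only two are held at a time. So $F_j$ is implicit, with storage $O((n+hR)L)$, and so are the matrices passed to Lemma~\ref{lem:round}. Earlier rounds are read from memory and never repeated. The subroutines are thus nested to constant depth, and the time is polynomial.

Finally, $r(r+1)/2\le m+3$ gives $r\le(\sqrt{8m+25}-1)/2\le\sqrt{2m}+1$.\qed

\section{Conclusions}\label{sec:concl}

Every SDP with a known trace bound can be solved in time polynomial in its size and in $\log(1/\eps)$ while storing only a constant number of vectors of length $m+n$. For sparse problems in exact arithmetic, this costs no more flops than a classical IPM. Regularity plays no role in the storage or the running time. It serves only to ensure that the output has the rank of the true solution, and its constants then enter through a logarithm. With one more logarithmic factor in storage, every SDP admits an output whose rank essentially meets the Barvinok--Pataki bound.

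We have not produced a practical solver, and we report no experiments. The main remaining question is whether the oracle count of Theorem~\ref{thm:arith} can be approached with short numbers. The techniques of~\cite{LNY,Kel} may help here. We also do not know whether the factor $\log m$ in Theorem~\ref{thm:rank} is needed.

\appendix
\section{Proof of Proposition~\ref{prop:rank}}\label{app}

For (a), suppose the claim fails. Then there are $\delta_j$-solutions $X_j$, with $\delta_j\to0$, such that $\lambda_{r_\star+1}(X_j)\ge\eps/(16mn^2)$. They are positive semidefinite with trace at most $2$, so a subsequence converges. The limit is an optimal solution of rank greater than $r_\star$, a contradiction.

For (b), let $X$ be a $\delta$-solution. Then
\[
\ip{Z_\star}X=\ip CX-b^\top y_\star-y_\star^\top(\A X-b)\le(1+\|y_\star\|)\delta .
\]
The range of $Z_\star$ has dimension $n-k$. By interlacing, the compression of $X$ to this range has an eigenvalue at least $\lambda_{k+1}(X)$. Hence $\ip{Z_\star}X\ge\lambda_\star\lambda_{k+1}(X)$, and the hypothesis on $\delta$ gives $\lambda_{k+1}(X)<\eps/(16mn^2)$. Every optimal solution has its range in the null space of $Z_\star$, so $r_\star\le k$. Strict complementarity says that some optimal solution has rank $k$.\qed

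\begin{thebibliography}{99}\small
\bibitem{Ali} F.~Alizadeh, Interior point methods in semidefinite programming with applications to combinatorial optimization, \emph{SIAM J. Optim.} 5 (1995).
\bibitem{ADV} M.~S. Andersen, J.~Dahl, and L.~Vandenberghe, Logarithmic barriers for sparse matrix cones, \emph{Optim. Methods Softw.} 28 (2013).
\bibitem{Bar} A.~I. Barvinok, Problems of distance geometry and convex properties of quadratic maps, \emph{Discrete Comput. Geom.} 13 (1995).
\bibitem{BYZ} S.~J. Benson, Y.~Ye, and X.~Zhang, Solving large-scale sparse semidefinite programs for combinatorial optimization, \emph{SIAM J. Optim.} 10 (2000).
\bibitem{Bla} M.~Blanchard, Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems, \emph{FOCS}, 2024.
\bibitem{BM} S.~Burer and R.~D.~C. Monteiro, A nonlinear programming algorithm for solving semidefinite programs via low-rank factorization, \emph{Math. Program.} 95 (2003).
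\bibitem{CEKSTV} L.~Chen, W.~Eberly, E.~Kaltofen, B.~D. Saunders, W.~J. Turner, and G.~Villard, Efficient matrix preconditioners for black box linear algebra, \emph{Linear Algebra Appl.} 343--344 (2002).
\bibitem{CM} D.~Cifuentes and A.~Moitra, Polynomial time guarantees for the Burer--Monteiro method, \emph{NeurIPS}, 2022.
\bibitem{DG} L.~Ding and B.~Grimmer, Revisiting spectral bundle methods: Primal-dual (sub)linear convergence rates, \emph{SIAM J. Optim.} 33 (2023).
\bibitem{DYCTU} L.~Ding, A.~Yurtsever, V.~Cevher, J.~A. Tropp, and M.~Udell, An optimal-storage approach to semidefinite programming using approximate complementarity, \emph{SIAM J. Optim.} 31 (2021); arXiv:1902.03373.
\bibitem{GTTT} S.~Gratton, D.~Titley-Peloquin, P.~Toint, and J.~Tshimanga Ilunga, Differentiating the method of conjugate gradients, \emph{SIAM J. Matrix Anal. Appl.} 35 (2014).
\bibitem{GM} M.~Gu and L.~Miranian, Strong rank revealing Cholesky factorization, \emph{Electron. Trans. Numer. Anal.} 17 (2004).
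\bibitem{HRVW} C.~Helmberg, F.~Rendl, R.~J. Vanderbei, and H.~Wolkowicz, An interior-point method for semidefinite programming, \emph{SIAM J. Optim.} 6 (1996).
\bibitem{HS} M.~R. Hestenes and E.~Stiefel, Methods of conjugate gradients for solving linear systems, \emph{J. Res. Nat. Bur. Standards} 49 (1952).
\bibitem{JKLPS} H.~Jiang, T.~Kathuria, Y.~T. Lee, S.~Padmanabhan, and Z.~Song, A faster interior point method for semidefinite programming, \emph{FOCS}, 2020.
\bibitem{Kel} J.~A. Kelner, Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations, arXiv:2609.38101, 2026.
\bibitem{LNY} Y.~Liu, H.-A. Nguyen, and J.~Yang, Numerical linear algebra in linear space, arXiv:2507.02433, 2025.
\bibitem{Nes} Y.~Nesterov, \emph{Introductory Lectures on Convex Optimization}, Kluwer, 2004.
\bibitem{NN} Y.~Nesterov and A.~Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.
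\bibitem{Pan} C.-T. Pan, On the existence and computation of rank-revealing LU factorizations, \emph{Linear Algebra Appl.} 316 (2000).
\bibitem{Pat} G.~Pataki, On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues, \emph{Math. Oper. Res.} 23 (1998).
\bibitem{SNS} N.~Shinde, V.~Narayanan, and J.~Saunderson, Memory-efficient structured convex optimization via extreme point sampling, arXiv:2006.10945, 2020.
\bibitem{SYZ} Z.~Song, M.~Ye, and L.~Zhang, Streaming semidefinite programs: $O(\sqrt n)$ passes, small space and fast runtime, arXiv:2309.05135, 2023.
\bibitem{SZ} Z.~Song and R.~Zhang, A matrix Lee--Sidford barrier and faster semidefinite programming, arXiv:2611.30757, 2026.
\bibitem{Stu} J.~F. Sturm, Error bounds for linear matrix inequalities, \emph{SIAM J. Optim.} 10 (2000).
\bibitem{TK} K.-C. Toh and M.~Kojima, Solving some large scale semidefinite programs via the conjugate residual method, \emph{SIAM J. Optim.} 12 (2002).
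\bibitem{WW} I.~Waldspurger and A.~Waters, Rank optimality for the Burer--Monteiro factorization, \emph{SIAM J. Optim.} 30 (2020).
\bibitem{WK} A.~L. Wang and F.~K{\i}l{\i}n\c{c}-Karzan, Accelerated first-order methods for a class of semidefinite programs, arXiv:2206.00224, 2022.
\bibitem{YB} J.~Yu and M.~Blanchard, Exponential memory/query-complexity tradeoffs in high-accuracy feasibility problems, arXiv:2611.29320, 2026.
\bibitem{CGAL} A.~Yurtsever, J.~A. Tropp, O.~Fercoq, M.~Udell, and V.~Cevher, Scalable semidefinite programming, \emph{SIAM J. Math. Data Sci.} 3 (2021).
\bibitem{sketchy} A.~Yurtsever, M.~Udell, J.~A. Tropp, and V.~Cevher, Sketchy decisions: Convex low-rank matrix optimization with optimal storage, \emph{AISTATS}, 2017.
\bibitem{ZL} R.~Y. Zhang and J.~Lavaei, Modified interior-point method for large-and-sparse low-rank semidefinite programs, arXiv:1703.10973, 2017.
\end{thebibliography}

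\end{document}
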